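\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\title{Forking, dividing and burden in arbitrary theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{maintheorem}{Main Theorem}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}

\def\M{\mathbb{M}}
\def\cU{\mathcal{U}}
\def\cS{\mathcal{S}}
\def\abar{\bar{a}}
\def\bbar{\bar{b}}
\def\xbar{\bar{x}}
\def\seq{\subseteq}
\def\vphi{\varphi}
\def\tp{\operatorname{tp}}
\def\bdn{\operatorname{bdn}}
\def\NIP{\operatorname{NIP}}
\def\NTP{\operatorname{NTP}}
\def\TP{\operatorname{TP}}

\def\Ind{\setbox0=\hbox{$x$}\kern\wd0\hbox to 0pt{\hss$\mid$\hss}
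\lower.9\ht0\hbox to 0pt{\hss$\smile$\hss}\kern\wd0}
\def\ind{\mathop{\mathpalette\Ind{}}\nolimits}

\begin{document}

\begin{abstract}
We prove that burden is sub-additive in every first-order theory, that is, $\bdn(ab/C)\leq\bdn(a/C)+\bdn(b/Ca)$. This answers a question of Chernikov, who had conjectured the special case of $\NTP_2$ theories. The proof rests on an amalgamation theorem for $\NTP_2$ partial types, in which the ambient theory is unrestricted. Using the description of forking in the Henson graph, we show that amalgamation can fail without the hypothesis on the type.
\end{abstract}

\maketitle

\section{Introduction}

Much of the value of forking and dividing lies in the dimensions they produce. Simple theories have weight, and $\NIP$ theories have dp-rank. Adler \cite{Adler} observed that both are captured by \emph{burden}, a version for types of Shelah's invariant $\kappa_{\mathrm{inp}}$ \cite{Shelah}. Burden is defined in every theory, and it is bounded for exactly those types that do not carry the tree property of the second kind. A basic requirement on a dimension is that it be sub-additive along a fibration. For burden, the best general result has been the following, from \cite{Che}.

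\begin{theorem*}[Chernikov]
In any theory, if $\bdn(a/C)\leq m$ and $\bdn(b/Ca)\leq n$, with $m$ and $n$ finite, then $\bdn(ab/C)\leq mn+m+n$.
\end{theorem*}

The expected bound is $m+n$. It holds in simple theories by the sub-additivity of weight, and in $\NIP$ theories by a theorem of Kaplan, Onshuus and Usvyatsov \cite{KOU}. Takahashi \cite{Tak} proved it for theories with dependent dividing, all of which are $\NTP_2$. Chernikov conjectured that it holds in every $\NTP_2$ theory \cite[Conjecture 2.7]{Che}, and asked whether it holds in arbitrary theories. Both problems are also raised in \cite{BC}, and both are recorded as open in \cite{CJ}.

The question for arbitrary theories has a difficulty of its own. Finite burden restricts the realizations of a type, but the formulas that measure burden take their parameters anywhere in the structure. In an $\NTP_2$ theory, these parameters are subject to the forking calculus that begins with the theorem of Chernikov and Kaplan \cite{CK} that forking equals dividing over extension bases. Outside $\NTP_2$ that calculus is not available. Conant \cite{Co} showed that its first step already fails in the Henson graphs, although every set there is an extension base. We show that tameness of the type alone is enough.

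\begin{maintheorem}
Let $T$ be any complete first-order theory. For all tuples $a,b$ and all sets $C$,
$$
\bdn(ab/C)\leq\bdn(a/C)+\bdn(b/Ca).
$$
\end{maintheorem}

We derive this from a statement about indiscernibles (Theorem \ref{all but n}). If $a$ has burden at most $n$, then all but $n$ members of any mutually indiscernible family of sequences can be moved, keeping their first terms fixed, so that they become mutually indiscernible over $a$. This is the analogue for burden of the main combinatorial result of \cite{KOU}.

Section \ref{local} develops forking for an $\NTP_2$ partial type in an arbitrary theory. It adapts arguments of Chernikov and Kaplan \cite{CK}, Ben Yaacov and Chernikov \cite{BC}, Simon \cite{Si} and Hanson \cite{Ha}. Other localizations of \cite{CK} appear in \cite[Section 4]{Che} and in the appendix of \cite{DH}. We give full proofs, because we need statements that assume nothing about the parameters. The new ingredients are the amalgamation theorem of Section \ref{amalg}, and the induction in Section \ref{subadd} that deduces sub-additivity from it. Section \ref{henson} shows that the amalgamation theorem fails in the Henson graph.

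\section{Model Theoretic Preliminaries}\label{prelim}

We work in a monster model $\M$ of a complete theory $T$. Sets, tuples and models are small, and tuples may be infinite. A \textbf{global type} is a complete type over $\M$. We write $a\ind_C b$ if $\tp(a/Cb)$ does not fork over $C$. The set $C$ is an \textbf{extension base} if no type over $C$ forks over $C$. A \textbf{coheir} over a model $M$ is a global type that is finitely satisfiable in $M$.

The following hold in every theory (see \cite[Section 2]{CK} and \cite{TZ}).

\begin{fact}\label{basics}$~$
\begin{enumerate}[$(a)$]
\item If $aa'\ind_C bb'$, then $a\ind_C b$ and $a\ind_{Cb'}b$.
\item (Left transitivity) If $a\ind_C bc$ and $b\ind_C c$, then $ab\ind_C c$.
\item (Extension) A partial type that does not fork over $C$ extends to a global type that does not fork over $C$. Hence, if $a\ind_C b$, then every tuple $e$ has a conjugate $e'$ over $Cb$ with $a\ind_C be'$.
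\item If $a\ind_C b$ and $I$ is a $C$-indiscernible sequence starting with $b$, then some $I'\equiv_{Cb}I$ is indiscernible over $Ca$.
\item A global type forks over $C$ if and only if it divides over $C$.
\item Every type over a model $M$ extends to a coheir. Coheirs over $M$ are $M$-invariant, and $M$-invariant types do not fork over $M$.
\end{enumerate}
\end{fact}

Suppose $s$ is an $A$-invariant global type and $B\supseteq A$. A \textbf{Morley sequence in $s$ over $B$} is a sequence with $b_i\models s|Bb_{<i}$ for all $i$. It is $B$-indiscernible, and we write $s^{(n)}|B$ for the type over $B$ of its first $n$ terms.

\begin{definition}
A global type $s$ is \textbf{anchored} in a model $M$ if it is finitely satisfiable in an infinite set $A\seq M$ such that $M$ is $|A|^+$-saturated.
\end{definition}

\begin{lemma}\label{anchored}
Suppose $s$ is anchored in $M$.
\begin{enumerate}[$(a)$]
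\item If $b\models s|MB$, then $B\ind_M b$.
\item If $(b_i)$ is a Morley sequence in $s$ over $M$, then $b_{\neq i}\ind_M b_i$ for all $i$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part $(a)$. Suppose $\theta(e,m,b)$ holds, with $e\in B$ and $m\in M$ finite. Choose $e'\in M$ with $e'\equiv_{Am}e$. Since $s$ is $A$-invariant, $\theta(e',m,b)$ holds. Thus $\tp(B/Mb)$ is finitely satisfiable in $M$.

Part $(b)$. We have $b_{<i}\ind_M b_i$ by part $(a)$, and $b_{>i}\ind_M b_{\leq i}$. Apply left transitivity.
\end{proof}

An array $(b_\sigma)$, indexed by a product of $r$ infinite linear orders, is \textbf{indiscernible} over $C$ if the type over $C$ of its restriction to a finite box depends only on the side lengths of the box. By Ramsey's theorem and compactness, from any array we can \textbf{extract} a $C$-indiscernible one, on any infinite index sets, that satisfies every formula over $C$ true of all subarrays of the appropriate dimensions. If part of the data was already $C$-indiscernible, then its type is preserved, and by an automorphism we may keep that part fixed. Mutually indiscernible sequences are extracted in the same way.

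We also use \textbf{Erd\H{o}s--Rado extraction}. Given a sufficiently long sequence, there is a $C$-indiscernible sequence each of whose finite parts has the same type over $C$ as some finite subsequence of the given one.

\begin{definition}
Let $\pi(x)$ be a partial type.
\begin{enumerate}
\item An \textbf{inp-pattern of depth $\kappa$} in $\pi$ consists of formulas $\vphi_j(x,y_j)$, integers $k_j$ and tuples $c_{j,t}$, for $j<\kappa$ and $t<\omega$, such that
\begin{enumerate}[$(i)$]
\item each \textbf{row} $\{\vphi_j(x,c_{j,t}):t<\omega\}$ is $k_j$-inconsistent,
\item for each $f:\kappa\to\omega$, the \textbf{path} $\{\vphi_j(x,c_{j,f(j)}):j<\kappa\}$ is consistent with $\pi$.
\end{enumerate}
\item The \textbf{burden} $\bdn(\pi)$ is the supremum of the depths of inp-patterns in $\pi$. We write $\bdn(a/C)$ for $\bdn(\tp(a/C))$.
\item $\pi$ is $\NTP_2$ if it has no inp-pattern of infinite depth in which $\vphi_j$ and $k_j$ are independent of $j$.
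\end{enumerate}
\end{definition}

By compactness, to show that $\pi$ is not $\NTP_2$ it suffices to find patterns of arbitrarily large finite depth and width, for a fixed formula and a fixed $k$. Clearly, types of finite burden are $\NTP_2$.

\begin{fact}[{\cite[Lemma 2.2 and Theorem 2.5]{Che}}]\label{submult}$~$
\begin{enumerate}[$(a)$]
\item If a partial type over $C$ has an inp-pattern of depth $\kappa$, then it has one whose rows are mutually indiscernible over $C$.
\item If $\tp(ab/C)$ has an inp-pattern of depth $\kappa\times\lambda$, then $\tp(a/C)$ has one of depth $\kappa$, or $\tp(b/Ca)$ has one of depth $\lambda$.
\end{enumerate}
\end{fact}

Applying this with $\kappa=\lambda$ a large infinite cardinal, we see that if $\pi(x)$ is $\NTP_2$, then so is $\pi(x_1)\cup\dots\cup\pi(x_n)$ for every $n$.

\section{Forking and dividing in an $\NTP_2$ type}\label{local}

In this section and the next, $\pi(x)$ is a fixed $\NTP_2$ partial type. We name its parameters, so that $\pi$ is over $\emptyset$. A \textbf{$\pi$-type} is a partial type containing $\pi(x)$. We say that $\Sigma(x,y)$ is \textbf{consistent along} a family $(b_i)$ if $\bigcup_i\Sigma(x,b_i)$ is consistent.

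If a $\pi$-type $\Sigma$ is inconsistent along an indiscernible sequence $I$, then some consequence of $\Sigma$ is $k$-inconsistent along $I$, for some $k$. Therefore:
\begin{enumerate}
\item[$(*)$] in any $\omega\times\omega$ array whose rows are conjugate to $I$ over the parameters of $\Sigma$, there is a path along which $\Sigma$ is inconsistent.
\end{enumerate}

The first lemma follows the treatment of array-dividing in \cite{BC}.

\begin{lemma}\label{diagonal}
Let $(b_\sigma)_{\sigma\in\omega^r}$ be an array, indiscernible over the parameters of a $\pi$-type $\Sigma(x,y)$. If $\Sigma$ is consistent along the diagonal $(b_{(u,\dots,u)})_{u<\omega}$, then it is consistent along the whole array.
\end{lemma}
\begin{proof}
Fix $w<\omega$. Call a sequence of boxes $(B_i)_{i<\omega}$ \emph{increasing} if each side of $B_i$ precedes the corresponding side of $B_{i+1}$. Say that a box has \emph{shape $j$} if its first $j$ sides have size $w$ and the others have size $1$. We show, by induction on $j\leq r$, that $\Sigma$ is consistent along the union of any increasing sequence of boxes of shape $j$. The case $j=0$ is the hypothesis, and the case $j=r$ gives the lemma.

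Suppose the claim holds for $j$ and fails for $j+1$. Then some consequence $\vphi$ of $\Sigma$ is inconsistent along any $n$ increasing boxes of shape $j+1$, for some $n$. Given $W<\omega$, take increasing boxes $B_i=\bigcup_{t<W}B_{i,t}$, where the $B_{i,t}$ have shape $j$ and differ only in coordinate $j+1$, which increases with $t$. Let $\chi_{h,t}$ be the conjunction of the formulas $\vphi(x,b_\sigma)$ for $\sigma\in B_{i,t}$ and $hn\leq i<(h+1)n$. For fixed $h$, the $\chi_{h,t}$ are $w$-inconsistent. Every path is consistent with $\pi$ by the induction hypothesis. As $W$ is arbitrary, this contradicts $\NTP_2$.
\end{proof}

The next two results are a form of Hanson's reliable coheirs \cite{Ha}.

\begin{lemma}\label{partition}
Let $s_1,\dots,s_j$ be coheirs of a type $p\in S(M)$, and let $w<\omega$. There is a finite set $B$ of realizations of $p$ such that, whenever $B=Z_1\cup\dots\cup Z_j$, some $Z_l$ contains a Morley sequence in $s_l$ over $M$ of length $w$.
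\end{lemma}
\begin{proof}
The case $j=1$ is clear. Suppose $B'$ works for $s_1,\dots,s_{j-1}$. We construct finite sets $B_v$, for $v\leq w$, such that any $Z\seq B_v$ that meets every $M$-conjugate of $B'$ inside $B_v$ contains a Morley sequence in $s_j$ of length $v$. Then $B=B_w$ is as required.

Let $B_0=\emptyset$. For each Morley sequence $\bbar$ in $s_j$ of length $v$ in $B_v$, choose an $M$-conjugate $B'_{\bbar}$ of $B'$ such that $\bbar$ is a Morley sequence over $MB'_{\bbar}$. Let $B_{v+1}$ be the union of $B_v$ and these sets. If $Z\seq B_{v+1}$ meets every conjugate of $B'$ inside $B_{v+1}$, then it contains some such $\bbar$ and some $b\in B'_{\bbar}$. The sequence $(b,\bbar)$ is a Morley sequence of length $v+1$.
\end{proof}

\begin{proposition}\label{witness}
Every $p\in S(M)$ has a coheir $r$ with the following property. If $b\models p$ and a $\pi$-type $\Sigma(x,b)$ divides over $M$, then $\Sigma$ is inconsistent along Morley sequences in $r$ over $M$.
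\end{proposition}
\begin{proof}
Let $\cS$ be the compact space of coheirs of $p$. Fix a sufficiently saturated $N\supseteq M$ and a coheir $\nu$ of $\tp(N/M)$. For each realization $b\in N$ of $p$, restricting $\nu$ to the variables of $b$ gives some $\nu_b\in\cS$.

There is $r\in\cS$ such that, for each neighborhood $U$ of $r$, each $s\in\cS$ and each $w$, the set $\{b:\nu_b\in U\}$ contains a Morley sequence in $s$ of length $w$. Otherwise finitely many offending neighborhoods cover $\cS$, and we contradict Lemma \ref{partition} by placing its finite set inside $N$. Passing to a cluster point, we find for each $s\in\cS$ and each $w$ a coheir $\tau_{s,w}$ of $s^{(w)}|M$ whose $w$ coordinates all have type $r$.

Now suppose $\Sigma(x,b)$ divides over $M$. Take a very long indiscernible sequence witnessing this, and a coheir of its type over $M$. Since $\cS$ has bounded size, infinitely many coordinates of this coheir have the same type $s\in\cS$. Restrict to those coordinates and take a Morley sequence. This is an array all of whose paths are Morley sequences in $s$. By $(*)$, some consequence $\vphi$ of $\Sigma$ is $k$-inconsistent along Morley sequences in $s$.

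A Morley sequence in $\tau_{s,w}$ is then an array of width $w$, in which $\vphi$ is $k$-inconsistent along each row, and each path is a Morley sequence in $r$. As $w$ is arbitrary and $\pi$ is $\NTP_2$, the type $\Sigma$ is inconsistent along Morley sequences in $r$.
\end{proof}

\begin{corollary}\label{fork divide}
If $C$ is an extension base, for example a model, then a $\pi$-type forks over $C$ if and only if it divides over $C$.
\end{corollary}
\begin{proof}
Suppose the $\pi$-type $\Sigma(x,b)$ implies a finite disjunction of formulas $\theta_l(x,b)$ that divide over $C$. Choose a model $M\supseteq C$ with $M\ind_C b$. Each $\theta_l(x,b)$ divides over $M$, by Fact \ref{basics}$(d)$. Proposition \ref{witness} gives a single $M$-indiscernible sequence along which every $\pi\cup\{\theta_l\}$ is inconsistent. By the pigeonhole principle, $\Sigma$ is inconsistent along it.
\end{proof}

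We can now localize the chain condition of \cite{BC}.

\begin{lemma}\label{chain}
Suppose the $\pi$-type $\Sigma(x,b_0)$ does not fork over $M$, and $(b_i)_{i<\omega}$ is $M$-indiscernible. Then $\bigcup_i\Sigma(x,b_i)$ does not fork over $M$.
\end{lemma}
\begin{proof}
Otherwise $\bigcup_{i<n}\Sigma(x,b_i)$ divides over $M$ for some $n$, by Corollary \ref{fork divide}. Extend the sequence to a very long indiscernible sequence $I$. Let $(I^t)_{t<\omega}$ be a Morley sequence in the coheir of $\tp(I/M)$ given by Proposition \ref{witness}. Regarding the $I^t$ as rows, we have an array in which $\Sigma$ is inconsistent along the union of any $n$ columns.

Erd\H{o}s--Rado extraction, applied to the columns, produces an $M$-indiscernible array with the same property. Its diagonal is an $M$-indiscernible sequence of conjugates of $b_0$, so $\Sigma$ is consistent along the diagonal. This contradicts Lemma \ref{diagonal}.
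\end{proof}

\begin{definition}
Two $\pi$-types $\Sigma(x,b)$ and $\Delta(x,c)$ are \textbf{compatible over $M$} if $\Sigma(x,b')\cup\Delta(x,c')$ does not fork over $M$ for some $b'\equiv_M b$ and $c'\equiv_M c$.
\end{definition}

For $\NTP_2$ theories, the next lemma is a version of Simon's amalgamation theorem \cite{Si}. The claim in its proof comes from the weak independence theorem of \cite{BC}.

\begin{lemma}\label{rearrange}
Suppose $\Sigma(x,b)$ and $\Delta(x,c)$ are compatible over $M$. Let $c_0,\dots,c_{k-1}$ be $M$-conjugates of $c$ with $bc_{<i}\ind_M c_i$ for all $i$. Then $\Sigma(x,b)\cup\bigcup_{i<k}\Delta(x,c_i)$ does not fork over $M$.
\end{lemma}
\begin{proof}
Call a pair $(b',c')$ \emph{good} if $\Sigma(x,b')\cup\Delta(x,c')$ does not fork over $M$.

\noindent\textit{Claim}: If $(b',e_0)$ is good, $(e_i)_{i<\omega}$ is $M$-indiscernible, and $b'\ind_M e_0e_1$, then $(b',e_1)$ is good.

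\noindent\textit{Proof}: The type $\tp(b'/Me_0e_1)$ does not divide over $Me_0$, and $(e_j)_{j>i}$ is $Me_i$-indiscernible. So there are $b_i$ with $b_ie_ie_j\equiv_M b'e_0e_1$ for all $i<j$. By extraction we may assume that $(b_ie_i)_{i<\omega}$ is $M$-indiscernible. Lemma \ref{chain} shows that $(b_0,e_1)$ is good, which proves the claim.

Now let $k=1$, and let $p$ be a global extension of $\tp(b/Mc_0)$ that does not fork over $M$. Using compatibility, build a very long sequence of good pairs $(b_\alpha,e_\alpha)$, all of the same type over $M$, with $e_\alpha\equiv_M c$ and $b_\alpha\models p|Mc_0b_{<\alpha}e_{<\alpha}$. By Erd\H{o}s--Rado extraction, some two of these pairs, with indices $\alpha<\beta$, start an $M$-indiscernible sequence. So $(b_\beta,e_\alpha)$ is good by Lemma \ref{chain}.

Let $e$ realize a coheir of $\tp(c/M)$ over $Me_\alpha c_0$. Since $b_\beta\ind_M e_\alpha c_0$, we may assume that $b_\beta\ind_M e_\alpha c_0e$. The pairs $(e_\alpha,e)$ and $(c_0,e)$ both start $M$-indiscernible sequences, and by compactness so does $(e,c_0)$. Two applications of the claim show that $(b_\beta,c_0)$ is good. Since $b_\beta\equiv_{Mc_0}b$, the pair $(b,c_0)$ is good.

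Finally, applying Lemma \ref{chain} to any $M$-indiscernible sequence starting with $bc_0$ shows that $\Sigma(x,b)\cup\Delta(x,c_0)$ is again compatible with $\Delta(x,c)$. The general case follows by induction on $k$.
\end{proof}

The last lemma of this section lets us witness dividing by a sequence that extends a prescribed Morley sequence. The construction is that of Kim's lemma in \cite{CK}.

\begin{lemma}\label{lift}
Suppose $s$ is anchored in $M$, $c\models s|M$, and $\psi(x,d)$ divides over $M$. Then there is an $M$-indiscernible sequence $(c_ud_u)_{u<\omega}$ of $M$-conjugates of $cd$ such that $(c_u)$ is a Morley sequence in $s$ over $M$, and $\pi\cup\{\psi(x,d_u):u<\omega\}$ is inconsistent.
\end{lemma}
\begin{proof}
Let $I$ be an $M$-indiscernible sequence, starting with $cd$, that witnesses the dividing. We choose rows $I_u=(c_{u,t}d_{u,t})_{t<\omega}\equiv_M I$ in turn. Given $I_{<u}$, let $c_{u,0}\models s|MI_{<u}$. By Lemma \ref{anchored}$(a)$ and Fact \ref{basics}$(d)$, we can choose $I_u$ so that $(c_{u,t})_t$ is indiscernible over $MI_{<u}$. Then $(c_{u,f(u)})_u$ is a Morley sequence in $s$ for every $f:\omega\to\omega$.

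These properties are preserved by extraction. So we may assume that the rows are mutually indiscernible over $M$, and also that they form an $M$-indiscernible sequence. All paths now have the same type over $M$, so the first column is as required by $(*)$.
\end{proof}

\section{Amalgamation}\label{amalg}

Suppose that $\Phi$ is compatible with an invariant type $q$. We show that any condition which holds along long Morley sequences in $q$ is consistent with $\Phi$, provided that it cannot distinguish between the terms of a suitable sequence of parameters for $\Phi$. No nonforking assumption is made on this second condition, and this will allow us to amalgamate over several different bases.

\begin{definition}
A tuple $(M,q,s,Y,\Phi)$ is \textbf{admissible} if
\begin{enumerate}[$(i)$]
\item $M$ is a model and $q(x)$ is an $M$-invariant global $\pi$-type,
\item $s$ is anchored in $M$, and $Y=(y_t)_{t<\omega}$ is a Morley sequence in $s$ over $M$,
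\item $\Phi(x,y)$ is a $\pi$-type without parameters, and $\Phi(x,y_0)$ is compatible over $M$ with $q|ME$ for every set $E$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{replace}
Let $(M,q,s,Y,\Phi)$ be admissible. Let $\xbar=(x_1,\dots,x_n)$, and let $\Theta(\xbar,c)$ be a partial type over a tuple $c$ such that $y_t\equiv_c y_0$ for all $t$. Suppose that, for every $k$, there are $k$ realizations of $\Theta(\xbar,c)$ whose concatenation realizes $q^{(kn)}|MY$. Then
$$
\Theta(\xbar,c)\cup\Phi(x_1,y_0)\cup\dots\cup\Phi(x_n,y_0)
$$
is consistent.
\end{theorem}
\begin{proof}
Suppose not. Then there are consequences $\theta(\xbar,z)$ of $\Theta$ and $\vphi(\xbar,y)$ of $\bigcup_\nu\Phi(x_\nu,y)$ such that $\theta(\xbar,c)\wedge\vphi(\xbar,y_t)$ is inconsistent for $t=0$, and hence for every $t$. Fix $h,w<\omega$. We will construct a pattern of depth $h$ and width $w$ in $\pi(x_1)\cup\dots\cup\pi(x_n)$, with $2$-inconsistent rows, for the formula $\theta(\xbar,z)\wedge\vphi(\xbar,y)$. This contradicts the remark after Fact \ref{submult}.

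Let $Z=(b_{i,t})_{i<h,\,t<w}$, ordered lexicographically, be a Morley sequence in $s$ over $M$. For $f:h\to w$, let $Z_f$ consist of the terms $b_{i,f(i)}$, and let $Z^f$ consist of the remaining terms. We choose tuples $\abar_f=(a_{f,1},\dots,a_{f,n})$, taking the functions $f$ in some order and choosing one coordinate at a time. If $P$ is the set of coordinates chosen before $a=a_{f,\nu}$, we require that
\begin{enumerate}
\item $a\ind_M ZP$,
\item $a\models q|MZ^fP$,
\item $a\models\Phi(x,b)$ for every $b$ in $Z_f$.
\end{enumerate}
To see that this is possible, note that $P\ind_M Z$ by (1) and left transitivity. Together with Lemma \ref{anchored}$(b)$, this gives
$$
P\cup\{b_{i',t'}:(i',t')\neq(i,t)\}\ind_M b_{i,t}
$$
for all $i$ and $t$. So Lemma \ref{rearrange} applies to the compatible types $q|MZ^fP$ and $\Phi(x,y_0)$, and to the terms of $Z_f$. It shows that the partial type described by (2) and (3) does not fork over $M$. By extension, that type has a realization satisfying (1).

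Now fix $i<h$ and $t<w$, and let $Y_{i,t}=(b_{i,t'})_{t'\neq t}$. If $f(i)=t$, then $Y_{i,t}$ is part of $Z^f$. So, by (2), the concatenation of the tuples $\abar_f$ with $f(i)=t$, in the order of their construction, is a Morley sequence in $q$ over $MY_{i,t}$. Also $Y_{i,t}\equiv_M(y_0,\dots,y_{w-2})$. By the hypothesis on $\Theta$ and an automorphism, there is a tuple $c_{i,t}$ such that
\begin{enumerate}
\item[(4)] $\theta(\abar_f,c_{i,t})$ holds whenever $f(i)=t$,
\item[(5)] $\theta(\xbar,c_{i,t})\wedge\vphi(\xbar,b_{i,t'})$ is inconsistent whenever $t'\neq t$.
\end{enumerate}
Consider the formulas $\theta(\xbar,c_{i,t})\wedge\vphi(\xbar,b_{i,t})$. By (5), each row is $2$-inconsistent. By (3) and (4), the path $f$ is realized by $\abar_f$, whose coordinates realize $\pi$. This is the required pattern.
\end{proof}

\begin{corollary}\label{simultaneous}
For $u<w$, let $(M_u,q_u,s_u,Y_u,\Phi_u)$ be admissible, with $Y_u=(y_{u,t})_{t<\omega}$. Suppose that the $Y_u$ are mutually indiscernible over $\bigcup_uM_u$, and that $\bigcup_{u<w}q_u^{(n)}|M_uY_u$ is consistent for every $n$. Then $\bigcup_{u<w}\Phi_u(x,y_{u,0})$ is consistent.
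\end{corollary}
\begin{proof}
We show by induction on $j\leq w$ that, for every $n$, the type
$$
\Gamma_{j,n}(x_1,\dots,x_n)=\bigcup_{u<j}\,\bigcup_{\nu=1}^n\Phi_u(x_\nu,y_{u,0})\ \cup\ \bigcup_{u\geq j}q_u^{(n)}|M_uY_u
$$
is consistent. The case $j=0$ is the hypothesis, and $\Gamma_{w,1}$ is the conclusion.

Assume the claim for some $j<w$, and fix $n$. Let $\Theta$ be obtained from $\Gamma_{j,n}$ by omitting the term with $u=j$. The sequence $Y_j$ is indiscernible over the parameters of $\Theta$. Any realization of $\Gamma_{j,kn}$ realizes $q_j^{(kn)}|M_jY_j$, and splits into $k$ consecutive $n$-tuples that each realize $\Theta$. So $\Gamma_{j+1,n}$ is consistent by Theorem \ref{replace}.
\end{proof}

\section{Sub-additivity of burden}\label{subadd}

Until the end of Proposition \ref{systems}, we fix a partial type $\pi(x)$ over $\emptyset$ with $\bdn(\pi)\leq n<\omega$, an integer $m>n$, and an indiscernible array $(a_\eta)_{\eta\in\omega^m}$ of realizations of $\pi$. Set $r=m-n$. We first choose $r$ of the coordinates by a counting argument.

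\begin{definition}
Let $X\seq\{1,\dots,m\}$ and $j\notin X$. Then $j$ is \textbf{separated over $X$} if there are a formula $\psi(x,z)$ and $k<\omega$ such that, for every $w<\omega$, there are $d_0,\dots,d_{w-1}$ satisfying the following.
\begin{enumerate}[$(i)$]
\item $\{\psi(x,d_t):t<w\}$ is $k$-inconsistent.
\item $\psi(a_\eta,d_{\eta_j})$ holds for all $\eta\in w^m$ that vanish on $X$.
\end{enumerate}
\end{definition}

Suppose $J$ is a set of coordinates that are separated over $X$. Their witnesses form a pattern of depth $|J|$ and arbitrary finite width, whose paths are realized by the $a_\eta$. By compactness, $|J|\leq n$. Hence, whenever $|X|<r$, some $j\notin X$ is not separated over $X$. After permuting the coordinates, we may assume that
\begin{enumerate}
\item[$(\dagger)$] for each $l<r$, the coordinate $l+1$ is not separated over $\{1,\dots,l\}$.
\end{enumerate}

Fix a nonprincipal ultrafilter $\cU$ on $\omega$, and write $\forall^{\cU}$ for the corresponding quantifier. Given an array $A=(b_\tau)_{\tau\in\omega^g}$ of realizations of $\pi$, define a global $\pi$-type $p_A$ by
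$$
\theta(x,e)\in p_A\iff(\forall^{\cU}\tau_g)\cdots(\forall^{\cU}\tau_1)\ \theta(b_\tau,e).
$$
This type is $A$-invariant, and the map $A\mapsto p_A$ commutes with automorphisms. If $g\geq1$, let $A_t$ be the $(g-1)$-dimensional array obtained by fixing $\tau_1=t$, and let $s_A=\lim_{t\to\cU}\tp(A_t/\M)$. Since the quantifier on $\tau_1$ is the innermost one,
\begin{equation}\label{agree}
A'\models s_A|E\quad\Longrightarrow\quad p_{A'}|E=p_A|E.
\end{equation}

For $\sigma\in\omega^l$, let $A^\sigma$ denote the \textbf{slice} $(a_{\sigma^\frown\tau})_{\tau\in\omega^{m-l}}$.

\begin{lemma}\label{nonfork}
Let $l<r$, and let $A$ have the same type as the slices $A^\sigma$ with $\sigma\in\omega^l$. If $s_A$ is anchored in $M$ and $A'\models s_A|M$, then $p_{A'}$ does not fork over $M$.
\end{lemma}
\begin{proof}
Otherwise some $\psi(x,d)\in p_{A'}$ divides over $M$. Apply Lemma \ref{lift} with $c=A'$. After strengthening $\psi$ by a finite part of $\pi$, we obtain a Morley sequence $(A'_u)_{u<\omega}$ in $s_A$ and tuples $d_u$ such that $\psi(x,d_u)\in p_{A'_u}$, and $\{\psi(x,d_u):u<\omega\}$ is $k$-inconsistent for some $k$.

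Fix $w<\omega$, and let $\sigma=(0,\dots,0)\in\omega^l$. By indiscernibility, $(A'_{w-1},\dots,A'_0)$ has the same type as $(A^{\sigma^\frown t})_{t<w}$. So there are $d'_t$, for $t<w$, such that the formulas $\psi(x,d'_t)$ are $k$-inconsistent and $\psi(x,d'_t)\in p_{A^{\sigma^\frown t}}$. Thus the set
$$
\{\tau\in\omega^{m-l-1}:\psi(a_{\sigma^\frown t^\frown\tau},d'_t)\text{ holds for all }t<w\}
$$
belongs to the iterated product of $\cU$.

Every set in an iterated product of $\cU$ contains a box with sides of size $w$. Indeed, choose $w$ values of the outermost coordinate whose fibers are large, intersect these fibers, and proceed by induction. By indiscernibility of $(a_\eta)$, an automorphism moves this box to $w^{m-l-1}$ while preserving the first $l+1$ indices. This shows that $l+1$ is separated over $\{1,\dots,l\}$, contradicting $(\dagger)$.
\end{proof}

\begin{definition}
An \textbf{$l$-system} is an indiscernible array $(d_\sigma)_{\sigma\in\omega^l}$, in which each $d_\sigma$ has a subtuple $A(d_\sigma)$ in a fixed position, such that $(A(d_\sigma))_\sigma\equiv(A^\sigma)_\sigma$. We write $p[d]$ for $p_{A(d)}$. The system is \textbf{consistent} if $\bigcup_\sigma p[d_\sigma]|d_\sigma$ is consistent.
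\end{definition}

In order to apply Corollary \ref{simultaneous}, we must pass from single realizations to Morley sequences.

\begin{lemma}\label{powers}
Suppose every $l$-system is consistent. Then $\bigcup_\sigma p[d_\sigma]^{(k)}|d_\sigma$ is consistent, for every $l$-system $(d_\sigma)$ and every $k$.
\end{lemma}
\begin{proof}
We use induction on $k$. Suppose $\abar$ realizes $p[d_\sigma]^{(k)}|d_\sigma$ for all $\sigma$. The tuples $\abar d_\sigma$ all have the same type, so by extraction we may assume that $(d_\sigma)$ is indiscernible over $\abar$. Then $(d_\sigma\abar)_\sigma$ is an $l$-system. So some $a$ realizes $p[d_\sigma]|d_\sigma\abar$ for all $\sigma$, and $\abar a$ realizes $p[d_\sigma]^{(k+1)}|d_\sigma$ for all $\sigma$.
\end{proof}

\begin{proposition}\label{systems}
For each $l\leq r$, every $l$-system is consistent.
\end{proposition}
\begin{proof}
The case $l=0$ is trivial. Assume the statement for some $l<r$, and let $(d_{\sigma,t})_{\sigma\in\omega^l,\,t<\omega}$ be an $(l+1)$-system. Let $\Phi(x,y)$ be the type such that $\Phi(x,d)=p[d]|d$ for every $d$ conjugate to the entries of the system. By Lemma \ref{diagonal}, it suffices to fix $w<\omega$ and show that $\Phi$ is consistent along the first $w$ diagonal entries.

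We first construct an $l$-system. Extend the range of the index $t$ to $\omega+\Lambda_0+\dots+\Lambda_{w-1}$, keeping the array indiscernible, where each $\Lambda_u$ is ordered as the negative integers. Set
$$
E_\sigma=(d_{\sigma,t})_{t<\omega},\qquad s_\sigma=\lim_{t\to\cU}\tp(d_{\sigma,t}/\M).
$$
Listed in decreasing order, the tuples $d_{\sigma,t}$ with $t\in\bigcup_u\Lambda_u$ form a Morley sequence in $s_\sigma$ over $E_\sigma$. Choose an $|E_\sigma|^+$-saturated model $M_\sigma\supseteq E_\sigma$ over which they still form a Morley sequence in $s_\sigma$. Let $d'_\sigma$ enumerate $M_\sigma$ together with all the $d_{\sigma,t}$. We can make these choices so that all $d'_\sigma$ have the same type. By extraction, we may then assume that $(d'_\sigma)_\sigma$ is indiscernible. It is an $l$-system, with $A(d'_\sigma)=(A(d_{\sigma,t}))_{t<\omega}$.

For $u<w$, let $\sigma(u)=(u,\dots,u)\in\omega^l$, and put
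$$
M_u=M_{\sigma(u)},\qquad s_u=s_{\sigma(u)},\qquad q_u=p[d'_{\sigma(u)}].
$$
Let $Y_u=(y_{u,t})_{t<\omega}$ list $(d_{\sigma(u),t})_{t\in\Lambda_u}$ in decreasing order. Then:
\begin{enumerate}
\item Each $Y_u$ is a Morley sequence in $s_u$ over $M_u$.
\item For all $t_0,\dots,t_{w-1}$, the tuple $(y_{u,t_u})_{u<w}$ has the same type as the first $w$ diagonal entries of the given system.
\item For every $k$, the type $\bigcup_uq_u^{(k)}|M_uY_u$ is consistent.
\end{enumerate}
Here (3) follows from the induction hypothesis and Lemma \ref{powers}. All three conditions are type-definable over $\bigcup_uM_u$, and they pass to infinite subsequences of the $Y_u$. So, by extraction, we may assume that the $Y_u$ are mutually indiscernible over $\bigcup_uM_u$.

We check that each $(M_u,q_u,s_u,Y_u,\Phi)$ is admissible. The type $q_u$ is $M_u$-invariant, and $s_u$ is anchored in $M_u$. Given a set $E$, let $y\models s_u|M_uE$. Then $A(y)$ realizes $s_A|M_uE$, where $A=A(d'_{\sigma(u)})$. By Lemma \ref{nonfork}, $p[y]$ does not fork over $M_u$. It contains $\Phi(x,y)$ by definition, and it contains $q_u|M_uE$ by \eqref{agree}. So $\Phi(x,y_{u,0})$ and $q_u|M_uE$ are compatible over $M_u$.

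By Corollary \ref{simultaneous}, $\bigcup_u\Phi(x,y_{u,0})$ is consistent. In view of (2), this finishes the proof.
\end{proof}

\begin{theorem}\label{all but n}
Suppose $\bdn(a/C)\leq n<\omega$, and let $I_j=(c_{j,t})_{t<\omega}$, for $j\in J$, be mutually indiscernible over $C$. Then there are $X\seq J$, with $|J\backslash X|\leq n$, and a tuple $a'$ such that
\begin{enumerate}[$(i)$]
\item $a'$ has the same type as $a$ over $C\cup\{c_{j,0}:j\in X\}$,
\item the sequences $I_j$, for $j\in X$, are mutually indiscernible over $Ca'$.
\end{enumerate}
\end{theorem}
\begin{proof}
Name the elements of $C$, and let $\pi=\tp(a)$. For $\sigma\in\omega^X$, write $c_\sigma=(c_{j,\sigma_j})_{j\in X}$. Call $X\seq J$ \emph{free} if there is $a'$ with $a'c_\sigma\equiv ac_{\bar 0}$ for all $\sigma\in\omega^X$. By extraction, it suffices to find a free set $X$ with $|J\backslash X|\leq n$.

First suppose $J=\{1,\dots,m\}$, where we may assume $m>n$. For $\eta\in\omega^m$, choose $a_\eta$ with $a_\eta c_\eta\equiv ac_{\bar 0}$. By extraction, we may assume that $(a_\eta c_\eta)_\eta$ is indiscernible. Permute the coordinates so that $(\dagger)$ holds, and let $X=\{1,\dots,m-n\}$. Then $(A^\sigma c_\sigma)_{\sigma\in\omega^X}$ is an $(m-n)$-system. Every entry $b$ of $A^\sigma$ satisfies $bc_\sigma\equiv ac_{\bar 0}$, where $\bar 0\in\omega^X$, and so the same is true of any realization of $p_{A^\sigma}|c_\sigma$. Thus $X$ is free by Proposition \ref{systems}.

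In general, a set is free if and only if all its finite subsets are free. The subsets of $J$ of size at most $n$ form a compact subspace of $2^J$. For finite $J'\seq J$, those $F$ for which $J'\backslash F$ is free form a closed subset, which is nonempty by the previous paragraph. These closed sets decrease as $J'$ grows. So they have a common point $F$, and $J\backslash F$ is free.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
If one of the burdens on the right is infinite, the inequality follows from Fact \ref{submult}$(b)$. So let $\bdn(a/C)=n$ and $\bdn(b/Ca)=n'$ be finite. Suppose that the formulas $\vphi_j(x,y,c_{j,t})$, for $j<m$, form an inp-pattern of finite depth $m$ in $\tp(ab/C)$. We may assume that the rows are mutually indiscernible over $C$, and that $\vphi_j(a,b,c_{j,0})$ holds for all $j$.

Let $X$ and $a'$ be given by Theorem \ref{all but n}. For each $\sigma\in\omega^X$ we have $a'c_\sigma\equiv_C ac_{\bar 0}$, so there is $b_\sigma$ with $a'b_\sigma c_\sigma\equiv_C abc_{\bar 0}$. The tuples $b_\sigma$ all realize the same type over $Ca'$, and this type is conjugate to $\tp(b/Ca)$. The formulas $\vphi_j(a',y,c_{j,t})$, for $j\in X$, form an inp-pattern in it. Hence $m-n\leq|X|\leq n'$.
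\end{proof}

We end this section with the usual consequences of sub-additivity.

\begin{corollary}
Let $X$ and $Y$ be nonempty type-definable sets of finite burden, in any theory.
\begin{enumerate}[$(a)$]
\item $\bdn(X\times Y)=\bdn(X)+\bdn(Y)$. In particular, $\bdn(X^k)=k\cdot\bdn(X)$.
\item If $Z$ is type-definable and $f:Z\to X$ is a definable map whose fibers have burden at most $k$, then $\bdn(Z)\leq\bdn(X)+k$.
\end{enumerate}
\end{corollary}
\begin{proof}
Let $C$ be a set over which everything is defined. By Fact \ref{submult}$(a)$, the burden of a partial type over $C$ is the supremum of the burdens of its completions over $C$. The upper bounds now follow from the Main Theorem, applied in part $(b)$ to the pair $(f(b),b)$. For the lower bound in part $(a)$, put the rows of a pattern in $X$ together with the rows of a pattern in $Y$.
\end{proof}

\section{Failure of amalgamation in the Henson graph}\label{henson}

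Let $T_3$ be the theory of the generic triangle-free graph, with edge relation $R$. Conant \cite{Co} proved that in $T_3$ all sets are extension bases, and that forking equals dividing for complete types. He also exhibited a formula that forks but does not divide, so the assumption on $\pi$ in Corollary \ref{fork divide} cannot be omitted. We show that the same holds for Theorem \ref{replace}. We need only the following case of the description of forking in \cite{Co}: if a vertex $a\notin B$ has at most one neighbor in $B$, then $a\ind_C B$ for every $C\seq B$.

\begin{proposition}
In $T_3$, Theorem \ref{replace} fails for the partial type $\pi(x)=\{x=x\}$.
\end{proposition}
\begin{proof}
Let $q$ be the unrealized global type of a vertex with no neighbors. It is finitely satisfiable in any model $M_0$. Indeed, neighborhoods are independent sets and $M_0$ has infinite chromatic number, so $M_0$ is not covered by finitely many neighborhoods and points. Hence $q$ is anchored in any $\aleph_1$-saturated model $M$.

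Let $Y=(y_t)_{t<\omega}$ be a Morley sequence in $q$ over $M$, and let $\Phi(x,y)$ be $xRy$. Given a set $E$, take $y\models q|ME$, and take a new vertex $a$ whose only neighbor in $MEy$ is $y$. Then $a\ind_M Ey$, and $a$ realizes $q|ME\cup\{xRy\}$. So $(M,q,q,Y,\Phi)$ is admissible.

Since $Y$ is an independent set, there is a vertex $c\notin M$ adjacent to every $y_t$. Let $\Theta(x,c)$ be $xRc$. There are arbitrarily large independent sets of neighbors of $c$, outside $MY$ and with no edges to $MY$. These are Morley sequences in $q$ over $MY$, so all the other hypotheses of the theorem hold. However, a realization of $xRc\wedge xRy_0$ would complete a triangle.
\end{proof}

\section{Final remarks}

In our proof, every inp-pattern used to reach a contradiction lies in a power of $\pi$. The independence required of the parameters comes from Lemma \ref{anchored}, which holds in any theory. The parameters themselves remain arbitrary, however. For dp-rank one can do better: after enlarging the base, the rank of a type is witnessed by sequences of its own realizations \cite{Che}. We do not know whether the analogous statement holds for burden.

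\begin{question}
Let $\pi$ be a partial type of finite burden $n$ in an arbitrary theory. Is there an inp-pattern of depth $n$ in $\pi$ whose formulas are over a fixed set, and whose varying parameters are finite tuples of realizations of $\pi$?
\end{question}

\end{document}
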